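\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\kF}{\mathfrak{F}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\kq}{\mathfrak{q}}
\newcommand{\kr}{\mathfrak{r}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\re}{\operatorname{Re}}
\DeclareMathOperator*{\Res}{Res}
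\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}

\title{The order of magnitude of the $\GL_n$ large sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider sums of length $N$ of Hecke eigenvalues of the cuspidal automorphic representations of $\GL_n$ over a number field with analytic conductor at most $Q$. For all $n$ and $N$, we prove unconditionally that the best constant in the large sieve inequality for these sums is $(NQ)^{o(1)}Q^{n+1}\sum_{k=0}^n(N/Q^{k+1})^{k/n}$. The upper bound is uniform over number fields of a given degree. It is a special case of a hybrid inequality of Gallagher's type for all Fourier coefficients.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $F$ be a number field of degree $d$, with adele ring $\A$, absolute norm $\N$, and absolute discriminant $D_F$. We write $\kF_n$ for the set of cuspidal automorphic representations of $\GL_n(\A)$ whose central character is unitary and trivial on $\R_{>0}$, and $\kF_n(Q)$ for the subset on which the analytic conductor $C(\pi)$ is at most $Q$. Let $L(s,\pi)=\sum_{\kn}\lambda_\pi(\kn)\N\kn^{-s}$. This paper concerns the least number $\Delta_n(N,Q)$ such that
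\[
\sum_{\pi\in\kF_n(Q)}\Big|\sum_{\N\kn\leq N}\lambda_\pi(\kn)a(\kn)\Big|^2\leq\Delta_n(N,Q)\sum_{\N\kn\leq N}|a(\kn)|^2
\]
for all complex $a(\kn)$. For $n=1$ and $F=\Q$, the classical large sieve gives $\Delta_1(N,Q)\ll N+Q^2$, the length of the sum plus the size of the family. By analogy, one might hope that
\begin{equation}\label{eq:hope}
\Delta_n(N,Q)\ll_{n,F,\epsilon}(NQ)^\epsilon(N+|\kF_n(Q)|).
\end{equation}
Here $|\kF_n(Q)|\gg_{n,F}Q^{n+1}$ for large $Q$, by work of Brumley and Mili\'cevi\'c \cite{BM}.

The first general bounds, due to Duke and Kowalski \cite{DK}, required progress towards the generalized Ramanujan conjecture (GRC). Thorner and Zaman \cite[Theorem 1.1]{TZ} removed this requirement by embedding the Hecke eigenvalues in the set of all Schur polynomials in the Satake parameters. For sums over $\kn$ coprime to the conductor of $\pi$, their theorem gives the constant $(NQ)^\epsilon(N+Q^{n^2+n}|\kF_n(Q)|)$. (See \cite[Section 1.1]{PT} for a correction to the exponent and for a related bound that follows from work of Jiang \cite{Jiang}.) Pascadi and Thorner \cite{PT} dropped the coprimality condition and proved
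\begin{equation}\label{eq:PT}
\Delta_n(N,Q)\ll_{n,d,\epsilon}(NQ)^\epsilon(N+Q^n|\kF_n(Q)|),
\end{equation}
together with the analogous bound for any subfamily. For fixed $F$, \eqref{eq:PT} is nontrivial only for $N>Q^n$, and it reaches \eqref{eq:hope} only for $N\geq Q^{2n+1}$. They record \eqref{eq:hope} as an open problem for every $n\geq2$.

We determine $\Delta_n(N,Q)$ up to a factor $(NQ)^{o(1)}$ in all ranges. Put
\[
\cB_n(N,Q)=Q^{n+1}\sum_{k=0}^n\Big(\frac{N}{Q^{k+1}}\Big)^{k/n}.
\]

\begin{theorem}\label{thm:upper}
If $n\geq1$, $\epsilon>0$, and $N,Q\geq1$, then $\Delta_n(N,Q)\ll_{n,d,\epsilon}Q^\epsilon\cB_n(N,Q)$.
\end{theorem}

\begin{theorem}\label{thm:lower}
If $n\geq1$, $\epsilon>0$, $N\geq1$, and $Q$ is sufficiently large in terms of $n$ and $F$, then $\Delta_n(N,Q)\gg_{n,F,\epsilon}(NQ)^{-\epsilon}\cB_n(N,Q)$.
\end{theorem}

\begin{remarks}~
\begin{enumerate}[1.]
\item The ratio of the terms of index $k$ and $k-1$ is $(N/Q^{2k})^{1/n}$. Therefore
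\begin{equation}\label{eq:ranges}
\cB_n(N,Q)\asymp_n\begin{cases}
Q^{n+1}&\text{if }N\leq Q^2,\\
Q^{n+1}(N/Q^{k+1})^{k/n}&\text{if }Q^{2k}\leq N\leq Q^{2k+2},\ 1\leq k\leq n-1,\\
N&\text{if }N\geq Q^{2n}.
\end{cases}
\end{equation}
In particular, $\cB_n(N,Q)\ll N+Q^{2n}$. Thus Theorem \ref{thm:upper} contains \cite[Theorem 1.1]{TZ} up to the removal of the coprimality condition, with the same uniformity in $F$.
\item The case $N=1$ gives $|\kF_n(Q)|\ll_{n,d,\epsilon}Q^{n+1+\epsilon}$. So \eqref{eq:hope} is true for $N\leq Q^2$ and for $N\geq Q^{2n}$, and it fails by a power of $Q$ whenever $N=Q^c$ with $2<c<2n$. Failures of this kind are known for holomorphic forms on $\Gamma_1(q)$ \cite{IL} and for cubic and quartic characters \cite{dFDH,DR}.
\item Neither theorem assumes GRC or any other unproved hypothesis.
\end{enumerate}
\end{remarks}

We deduce Theorem \ref{thm:upper} from a more flexible inequality. It allows all of the Fourier coefficients $s_\nu(\pi)$ defined in \eqref{eq:schur}, which include the Dirichlet coefficients of $L(s,\pi)$ and, up to sign, those of $L(s,\pi)^{-1}$. It also lets one prescribe a part of the local conductors $C_v(\pi)$. We call a set $\cS$ of unitary cuspidal representations {\it well-spaced} if $\pi\in\cS$ and $\pi\otimes|\det|^{it}\in\cS$ imply that $t=0$ or $|t|\geq1$. Every subset of $\kF_n$ is well-spaced.

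\begin{theorem}\label{thm:hybrid}
Let $m$ be an idele whose normalized absolute values $X_v=|m|_v$ are all at least $1$, and put $X=\prod_vX_v$. Let $N,Q\geq1$, and let $\cS$ be a well-spaced set of unitary cuspidal automorphic representations of $\GL_n(\A)$, each satisfying
\begin{equation}\label{eq:family}
D_F^n\prod_v\max\{1,C_v(\pi)/X_v\}\leq Q.
\end{equation}
Then for all $\epsilon>0$ and all complex $a(\nu)$,
\[
\sum_{\pi\in\cS}\Big|\sum_{\N\nu\leq N}s_\nu(\pi)a(\nu)\Big|^2\ll_{n,d,\epsilon}(QX)^\epsilon X^nQ^{n+1}\sum_{k=0}^n\Big(\frac{N}{X^kQ^{k+1}}\Big)^{k/n}\sum_{\N\nu\leq N}|a(\nu)|^2.
\]
\end{theorem}

For $n=1$, the constant is $(QX)^\epsilon(N+XQ^2)$, as in Gallagher's hybrid large sieve \cite{Gallagher}. For general $n$, it is $(QX)^\epsilon(N+X^nQ^{n+1})$ when $N\leq XQ^2$ or $N\geq X^{2n-1}Q^{2n}$. For short sums and trivial central character, the Kuznetsov formula gives sharp results at a fixed level \cite{Blomer} and in the archimedean aspect \cite{Jana}. We do not claim that Theorem \ref{thm:hybrid} is sharp in $X$ or in $D_F$.

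\subsection*{Notation}
The value of $\epsilon>0$ may change from line to line. In Sections \ref{sec:L}--\ref{sec:upper}, implied constants depend only on $n$, $d$, $\epsilon$, and fixed test functions and orders of differentiation. In Section \ref{sec:lower}, they may also depend on $F$. We put $d(v)=2$ at complex places and $d(v)=1$ at all others. The standard norm $\|\cdot\|$ on $F_v^n$ is Euclidean or Hermitian if $v\mid\infty$, and is the maximum norm otherwise.

\subsection*{Overview of the paper}
Section \ref{sec:L} collects what we need about $L$-functions. In Section \ref{sec:test}, we attach to each $\pi$ a test function whose Fourier transform is concentrated on adelic vectors of small height. In Section \ref{sec:upper}, we prove Theorems \ref{thm:upper} and \ref{thm:hybrid} by counting rational points. In Section \ref{sec:lower}, we prove Theorem \ref{thm:lower} using the functional equation for $\GL_n\times\GL_k$.

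\section{Properties of $L$-functions}\label{sec:L}

\subsection{Standard $L$-functions}
Let $\pi$ be a unitary cuspidal representation of $\GL_n(\A)$ with arithmetic conductor $\kq_\pi$. As in \cite[Section 2]{TZ}, write
\[
L(s,\pi_\kp)=\prod_{j=1}^n(1-\alpha_{j,\pi}(\kp)\N\kp^{-s})^{-1},\qquad L(s,\pi_v)=\prod_{j=1}^n\Gamma_v(s+\mu_{j,\pi}(v))\quad(v\mid\infty).
\]
Some $\alpha_{j,\pi}(\kp)$ vanishes if and only if $\kp\mid\kq_\pi$. By \cite{LRS,MS},
\begin{equation}\label{eq:LRS}
|\alpha_{j,\pi}(\kp)|\leq\N\kp^{\theta_n},\qquad\re\mu_{j,\pi}(v)\geq-\theta_n,\qquad\theta_n=\tfrac12-\tfrac1{n^2+1}.
\end{equation}
Let $C_\kp(\pi)$ be the norm of the $\kp$-part of $\kq_\pi$, and let $C_v(\pi)=\prod_j(3+|\mu_{j,\pi}(v)|^{d(v)})$ for $v\mid\infty$. Then $C(\pi)=D_F^n\prod_vC_v(\pi)$.

The letter $\nu$ denotes a sequence $(\nu_\kp)_\kp$ of partitions with at most $n$ parts, almost all of them empty. With $s_{\nu_\kp}$ the Schur polynomial, we put
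\begin{equation}\label{eq:schur}
\kn(\nu)=\prod_\kp\kp^{|\nu_\kp|},\qquad\N\nu=\N\kn(\nu),\qquad s_\nu(\pi)=\prod_\kp s_{\nu_\kp}(\alpha_{1,\pi}(\kp),\ldots,\alpha_{n,\pi}(\kp)).
\end{equation}
If every $\nu_\kp$ has at most one part, then $s_\nu(\pi)=\lambda_\pi(\kn(\nu))$. This is automatic when $\kn(\nu)$ is squarefree. There are $O(b^\epsilon)$ sequences $\nu$ with $\N\nu=b$.

\subsection{Rankin--Selberg $L$-functions}
The local $L$- and $\epsilon$-factors of $\pi\times\pi'$ are those of the tensor product of the local Langlands parameters. In particular, if one of $\pi_\kp,\pi'_\kp$ is unramified, then by Cauchy's identity $L(s,\pi_\kp\times\pi_\kp')$ is the Euler factor at $\kp$ of $\sum_\nu s_\nu(\pi)s_\nu(\pi')\N\nu^{-s}$. If $\rho$ is a local parameter and $\beta$ is an unramified character, then
\begin{equation}\label{eq:eps}
\epsilon(\tfrac12,\rho\otimes\beta)=\beta(\varpi_\kp)^{c}\,\epsilon(\tfrac12,\rho),
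\end{equation}
where $\varpi_\kp$ is a uniformizer and the integer $c$ depends only on $\kp$ and on the dimension and conductor of $\rho$ \cite{Tate}.

Li \cite[Theorem 2]{Li} proved that $(s-1)L(s,\pi\times\tilde\pi)\ll C(\pi)^\epsilon$ for $1<s\leq2$. By \eqref{eq:LRS}, each ramified Euler factor of $\sum_\nu|s_\nu(\pi)|^2\N\nu^{-s}$ is $O(1)$ in this range, and so is $L(s,\pi_\kp\times\tilde\pi_\kp)^{-1}$. Hence
\begin{equation}\label{eq:Li}
R_\pi:=\Res_{s=1}\sum_\nu\frac{|s_\nu(\pi)|^2}{\N\nu^s}\ll C(\pi)^\epsilon,\qquad\sum_{\N\nu\leq Y}|s_\nu(\pi)|^2\ll C(\pi)^\epsilon Y^{1+\epsilon}.
\end{equation}

Fix a smooth $\phi\geq0$ that is supported in $[\frac14,4]$ and satisfies $\phi\geq1$ on $[\frac12,2]$, and let $\tilde\phi$ be its Mellin transform. Let $\pi\in\kF_n$ and $\pi'\in\kF_{n'}$. Write $\cC=D_F^{nn'}\N\kq_{\pi\times\pi'}$ for the conductor of $L(s,\pi\times\pi')$ and $\epsilon(\pi\times\pi')$ for its root number. Mellin inversion and the functional equation give
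\begin{multline}\label{eq:FE}
\sum_\kn\lambda_{\pi\times\pi'}(\kn)\phi\Big(\frac{\N\kn}Y\Big)\\
=\tilde\phi(1)Y\Res_{s=1}L(s,\pi\times\pi')+\epsilon(\pi\times\pi')\frac Y{\sqrt\cC}\sum_\kn\overline{\lambda_{\pi\times\pi'}(\kn)}\,\phi^*\Big(\frac{Y\N\kn}\cC\Big).
\end{multline}
The residue vanishes unless $\pi'=\tilde\pi$. If $\pi$ and $\pi'$ are spherical at infinity, then
\[
\phi^*(y)=\frac1{2\pi i}\int_{(2)}\tilde\phi(1-s)\prod_{v\mid\infty}\prod_{j,j'}\frac{\Gamma_v(s+\overline{\mu_{j,\pi}(v)}+\overline{\mu_{j',\pi'}(v)})}{\Gamma_v(1-s+\mu_{j,\pi}(v)+\mu_{j',\pi'}(v))}\,y^{-s}ds.
\]
Regard the parameters and their conjugates as independent complex variables of modulus at most $\frac1{10}$. The integrand is then holomorphic in these variables and in $\re(s)\geq\frac14$. So $\phi^*$ is holomorphic on this polydisc, and uniformly on it,
\begin{equation}\label{eq:dual}
|\phi^*(y)|+|y(\phi^*)'(y)|\ll_By^{-1/4}(1+y)^{-B}\qquad(B\geq0).
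\end{equation}

\section{Test functions}\label{sec:test}

Let $G=\GL_n$, let $U$ be the group of upper triangular unipotent matrices, and let $P$ be the stabilizer of the row vector $e_n=(0,\ldots,0,1)$. Let $K=\prod_\kp K_\kp$ with $K_\kp=G(\cO_\kp)$, and let $K_1(\kq)\subseteq K$ be the stabilizer of $e_n$ modulo $\kq$. Whittaker functions are taken with respect to the standard character $\psi$ of $F\backslash\A$. The adelic quotients of all unipotent groups, including $F^n\backslash\A^n$, have volume one.

\subsection{Archimedean places}
Let $v\mid\infty$, and let $\pi_v$ be a component of a unitary cuspidal representation. The formula $\|W\|^2=\int_{U_v\backslash P_v}|W|^2$ defines a $G_v$-invariant norm on its Whittaker model \cite{Baruch,JS}. Moreover, each $f\in\mathcal K_v:=C_c^\infty(U_v\backslash P_v,\psi)$ is the restriction of a unique element $W_f$ of this model (\cite[Proposition 5]{Jacquet}, \cite[Theorem 1]{Kemarsky}).

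The next lemma serves the purpose of the analytic newvectors of Jana and Nelson \cite{JN}, at real and complex places alike. For earlier uses of the center of the enveloping algebra in the study of the Kirillov model, see \cite{Jacquet,Nelson}.

\begin{lemma}\label{lem:capelli}
There are numbers $c_i(\pi_v)\ll C_v(\pi)^{1/d(v)}$, $0\leq i\leq nd(v)$, with the following property. For each $Y\in\operatorname{Lie}(G_v)$, there are linear operators $T_{Y,i}$ on $\mathcal K_v$, independent of $\pi$, such that $YW_f=\sum_ic_i(\pi_v)W_{T_{Y,i}f}$.
\end{lemma}

\begin{proof}
The complexified Lie algebra is a sum of $d(v)$ copies of $\mathfrak{gl}_n(\mathbb C)$. We work in one copy, with matrix units $E_{ij}$. Let $\mathcal J$ be the right ideal of its enveloping algebra generated by the $E_{ij}-d\psi(E_{ij})$ with $i<j$. Then $(ZW)(1)=0$ for all $Z\in\mathcal J$ and all Whittaker functions $W$. Here $d\psi(E_{i,i+1})=c\neq0$, and $d\psi(E_{ij})=0$ for $j>i+1$.

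Put $A_{ij}=E_{ij}+(u+j-1)\delta_{ij}$. The Capelli determinant
\[
Z_n(u)=\sum_{w\in S_n}\operatorname{sgn}(w)A_{w(n),n}A_{w(n-1),n-1}\cdots A_{w(1),1}
\]
has central coefficients \cite{HU}. It acts on $\pi_v$ by $\prod_j(u+\frac{n-1}2+l_j)$, where $(l_j)$ is the infinitesimal character. By the Langlands classification and \eqref{eq:LRS}, we have $\prod_j(1+|l_j|)\ll C_v(\pi)^{1/d(v)}$. We take the $c_i(\pi_v)$ to be $1$ and the eigenvalues of the lower coefficients of $Z_n(u)$ in each copy.

Reduce each monomial of $Z_n(u)$ modulo $\mathcal J$, starting from the left. It survives only if, for some $j$, we have $w(j)=n$ and $w(i)=i-1$ for all $i>j$. Hence
\[
Z_n(u)\equiv\sum_{j=1}^n(-c)^{n-j}A_{nj}Z_{j-1}(u)\pmod{\mathcal J}.
\]
The polynomial $Z_{j-1}(u)$ is monic of degree $j-1$, and its coefficients lie in the enveloping algebra $\mathcal U$ of $P$. Let $\mathcal M$ be the right $\mathcal U$-module generated by $\mathcal J$ and the coefficients of $Z_n(u)$. It contains $\mathcal U$. Comparing coefficients of $u^{j-1}$ for $j=n,n-1,\ldots,1$ in turn shows that every $E_{nj}$ lies in $\mathcal M$. Thus $\mathcal M$ contains the whole Lie algebra.

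Consequently $(YW)(1)=\sum_ic_i(\pi_v)(Y_iW)(1)$, where the $Y_i$ lie in the enveloping algebra of $P_v$, depend linearly on $Y$, and do not depend on $\pi$. Apply this to $\operatorname{Ad}(p)Y$ and $\pi_v(p)W_f$ for $p\in P_v$. We obtain $(YW_f)|_{P_v}=\sum_ic_i(\pi_v)T_{Y,i}f$, where the $T_{Y,i}$ are differential operators with smooth coefficients. (To make each $T_{Y,i}f$ equivariant under $U_v$, use this formula for $p$ in a smooth section of $U_v\backslash P_v$, given by the Iwasawa decomposition, and extend.)
\end{proof}

\subsection{The global test function}
Let $\delta$ be a finite idele that generates the different, and put $g_0=\operatorname{diag}(\delta^{1-n},\ldots,\delta^{-1},1)$. Then $|\det g_0|=D_F^{n(n-1)/2}$. Let $\varpi^\nu$ be the diagonal matrix of powers of uniformizers with exponents $\nu$, and let $\delta_B$ be the modular character of the Borel subgroup. The finite part of $\pi$ has a $K_1(\kq_\pi)$-invariant Whittaker function $W^{\mathrm{new}}$. By \cite[Theorem 4.1]{Miyauchi} (see also \cite{Matringe}), we can normalize it so that
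\begin{equation}\label{eq:new}
W^{\mathrm{new}}(g_0\varpi^\nu)=\delta_B^{1/2}(\varpi^\nu)s_\nu(\pi)
\end{equation}
whenever $\nu_\kp$ has fewer than $n$ parts for each $\kp\mid\kq_\pi$. It vanishes at non-dominant exponents. For all other $\nu$, we have $s_\nu(\pi)=0$.

We normalize the measure on $U_\infty\backslash G_\infty$ by $\int|W(g)|^2\Phi(e_ng)|\det g|\,dg=\|W\|^2\int\Phi$, with Lebesgue measure on the right. At the finite places, we give $U\backslash Ug_0K$ volume one. This fixes a Haar measure on $G(\A)$. For a cusp form $\varphi$, let $\|\varphi\|^2$ be the integral of $|\varphi|^2$ over the part of $G(F)\backslash G(\A)$ where $1\leq|\det g|\leq e$.

We consider functions $\Psi(g,x)$ of $g\in G(F)\backslash G(\A)$ and a row vector $x\in\A^n$, on which $G(\A)$ acts by $(g'\cdot\Psi)(g,x)=\Psi(gg',xg')$. A {\it word} $\cD$ is a composition of operators, each of which is either the action of an element of a fixed basis of $\operatorname{Lie}(G_\infty)$ or multiplication by a real coordinate of $x_\infty$. For a column vector $y\in\A^n$, put
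\[
\hat\Psi(g,y)=\int_{\A^n}\Psi(g,x)\psi(\delta^{-1}xy)\,dx,\qquad h(y)=\prod_v\|(y_v,1)\|^{d(v)}.
\]
We normalize $dy$ so that Plancherel's formula holds.

\begin{proposition}\label{prop:test}
There is a nonzero $f_\infty\in C_c^\infty(U_\infty\backslash G_\infty,\psi)$, depending only on $n$ and the signature of $F$, such that each unitary cuspidal $\pi$ admits a smooth function $\Psi_\pi$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item Each $\Psi_\pi(\cdot,x)$ lies in $\pi$. The function $\Psi_\pi$ is $K$-invariant and compactly supported in $x$. It vanishes unless $x\neq0$ and $x$ is integral at all finite places.
\item Let $W_\pi(\cdot,x)$ be the Whittaker function of $\Psi_\pi(\cdot,x)$. If $g\in g_\infty g_0\varpi^\nu K$, then
\[
W_\pi(g,e_ng)=f_\infty(g_\infty)\delta_B^{1/2}(\varpi^\nu)s_\nu(\pi).
\]
\item For each word $\cD$, we have $\int\|\hat{\cD\Psi_\pi}(\cdot,y)\|^2dy\ll|\det g_0|R_\pi$.
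\item If \eqref{eq:family} holds and $Q_0=Q/D_F^n$, then for each integer $A\geq0$,
\[
\int(h(m^{-1}y)/Q_0)^{2A}\|\hat\Psi_\pi(\cdot,y)\|^2dy\ll|\det g_0|R_\pi.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We take $\Psi_\pi(\cdot,x)$ to be the cusp form with Whittaker function $\bigotimes_v\Psi_v(x_v)$, where the factors are as follows. If $\kp\nmid\kq_\pi$, then $\Psi_\kp(x)=W_\kp^{\mathrm{new}}$ on $\cO_\kp^n$. If $\kp\mid\kq_\pi$, then $\Psi_\kp(e_nk)=\pi_\kp(k)^{-1}W_\kp^{\mathrm{new}}$ for $k\in K_\kp$. In both cases, $\Psi_\kp$ vanishes elsewhere. It is well defined and periodic modulo $\kq_\pi\cO_\kp^n$, so its Fourier transform is supported where $\|y_\kp\|\leq C_\kp(\pi)$.

For $v\mid\infty$ and $x_n\neq0$, let $b(x)$ be the identity matrix with its last row replaced by $x$. Fix nonzero $f\in\mathcal K_v$ and $\chi\in C_c^\infty(\{x\in F_v^n\colon x_n\neq0\})$, and put
\begin{equation}\label{eq:arch}
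\Psi_v(x)=\chi(x)\pi_v(b(x))^{-1}W_f.
\end{equation}
If $g=pb(x)$ with $p\in P_v$, then $\Psi_v(e_ng)(g)=\chi(x)f(p)$, which does not depend on $\pi$. Together with \eqref{eq:new}, this gives (i) and (ii).

The $L^2$-norm of \eqref{eq:arch} is $\|\chi\|_2\|f\|_2$. We have
\[
(g\cdot\Psi_v)(x)=\chi(xg)\pi_v(b(x))^{-1}\pi_v(p)W_f,\qquad p=b(x)gb(xg)^{-1}\in P_v.
\]
So a word sends \eqref{eq:arch} to a finite sum of functions of the same shape, with $\chi$ and $f$ independent of $\pi$. By Lemma \ref{lem:capelli}, a partial derivative in $x$ does the same, except that it introduces coefficients of size $O(C_v(\pi)^{1/d(v)})$. Thus $\cD\Psi_v$ has $L^2$-norm $O(1)$, and $(1+\|y\|^{d(v)}/X_v)^A\hat\Psi_v(y)$ has $L^2$-norm $O(\max\{1,C_v(\pi)/X_v\}^A)$.

It remains to pass to global norms. For $\varphi\in\pi$ with Whittaker function $W$ and a Schwartz--Bruhat function $\Phi$, the Rankin--Selberg method \cite[Section 4]{JS} gives
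\[
\|\varphi\|^2\int_{\A^n}\Phi=\Res_{s=1}\int_{U(\A)\backslash G(\A)}|W(g)|^2\Phi(e_ng)|\det g|^sdg.
\]
Take $W=W_\infty\otimes W^{\mathrm{new}}$, and let the finite part of $\Phi$ be the indicator function of the integral vectors congruent to $e_n$ modulo $\kq_\pi$. By \eqref{eq:new}, the right side equals $[K:K_1(\kq_\pi)]^{-1}|\det g_0|R_\pi\|W_\infty\|^2\int\Phi_\infty$. The support of $\prod_\kp\Psi_\kp$ consists of $[K:K_1(\kq_\pi)]$ residue classes modulo $\kq_\pi$. Hence the integral of $\|\Psi_\pi(\cdot,x)\|^2$ over the finite part of $x$ is $|\det g_0|R_\pi\|\Psi_\infty(x_\infty)\|^2$. This holds for any choice of the archimedean factor, so (iii) and (iv) follow from the local bounds.
\end{proof}

\section{Proof of Theorems \ref{thm:upper} and \ref{thm:hybrid}}\label{sec:upper}

\subsection{Overview of the strategy}
Like Thorner and Zaman, we dualize and then sum over all $\nu$. The arguments of \cite{DK,PT,TZ} next expand the square and estimate each Rankin--Selberg sum separately. We keep the square intact and bound the whole sum by one Rankin--Selberg integral. For $\GL_2$ and a fixed level, this is a classical device \cite[Theorem 3.2]{Iwaniec}.

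The integrand is a mean square over a lattice of rank $n$, to which we apply the proof of the additive large sieve. Over $\Q$, the frequencies that occur are the points of $\Q^n/\mathbb Z^n$ of order at most $Q$. There are about $Q^{n+1}$ of them, and they cluster on rational affine subspaces, as Zhao \cite{Zhao} observed for the standard lattice. Our lattice varies, and the clustering worsens as it degenerates. Cuspidality limits the degeneration. The term of index $k$ in $\cB_n$ comes from the subspaces of codimension $k$.

\subsection{Heights}
Given $g\in G(\A)$ and $y\in\A^n$, we define two norms on each space $F_v^n$ of column vectors by
\[
\|z\|_1=\|\delta_vg_v^{-1}z\|,\qquad\|z\|_2=\min_{c\in F_v}\|(\delta_vg_v^{-1}z+cy_v,c)\|\leq\|z\|_1.
\]
If $V\subseteq F^n$ is a subspace with basis $z_1,\ldots,z_j$, its heights are $H_i(V)=\prod_v\|z_1\wedge\cdots\wedge z_j\|_i^{d(v)}$. A subquotient with the induced norms has height $H_i(V'/V)=H_i(V')/H_i(V)$. We have $H_2\leq H_1$ on all subquotients.

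Let $h_V(y)=h(y')$, where $y'_v$ is a shortest vector in $y_v+g_v^{-1}V_v$. Computing the norm of the wedge product of $(y_v,1)$ and the $(\delta_vg_v^{-1}z_i,0)$ in two ways, we find that
\begin{equation}\label{eq:twoways}
H_1(V)h_V(y)=h(y)H_2(V).
\end{equation}
In particular, $H_1(F^n)=h(y)H_2(F^n)$.

We recall the canonical filtration \cite[Section 1]{Grayson}. A height $H$ satisfies $H(V+V')H(V\cap V')\leq H(V)H(V')$, and only finitely many subspaces have height below a given bound. The facts below use only these two properties, so they also hold for $H=H_1^\theta H_2^{1-\theta}$ with $0\leq\theta\leq1$.

The {\it slope} of a nonzero subquotient $W$ is $\log H(W)/\dim W$. Let $\sigma^-(W)$ be the least slope of a nonzero subspace of $W$, and let $\sigma^+(W)$ be the greatest slope of a nonzero quotient. For a filtration of $W$ with graded pieces $W_i$, we have $\sigma^-(W)\geq\min_i\sigma^-(W_i)$ and $\sigma^+(W)\leq\max_i\sigma^+(W_i)$. There is a unique flag $0=V_0\subset\cdots\subset V_s=F^n$ whose graded pieces satisfy $\sigma^-=\sigma^+$ and have strictly increasing slopes. If these slopes, repeated according to dimension, are $b_1\leq\cdots\leq b_n$, then every $V$ satisfies $\log H(V)\geq b_1+\cdots+b_{\dim V}$. Any $V$ with $\sigma^+(V)<\sigma^-(F^n/V)$ belongs to the flag.

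Write $\sigma_i^\pm$ when $H=H_i$. For $0\neq V\neq F^n$, define
\[
\kappa_V(g,y)=D_F^{-1}\exp\big(\sigma_2^-(F^n/V)-\sigma_1^+(V)\big),\qquad\kappa(g,y)=\max\{1,\sup_V\kappa_V(g,y)\}.
\]
If $\kappa_V>1$, then $V$ belongs to the canonical flag of $H_2$. So there is at most one such $V$ in each dimension. The function $\kappa$ is left $G(F)$-invariant in $g$, and it measures how far $(g,y)$ lies in the cusp.

\begin{lemma}\label{lem:height}
If $\dim V=j\geq1$ and $k=n-j$, then
\[
H_1(V)^jH_2(V)^k\geq H_1(F^n)^j\big(h(y)(D_F\kappa)^{n-1}\big)^{-jk}.
\]
\end{lemma}

\begin{proof}
Take $\theta=j/n$ and $H=H_1^\theta H_2^{1-\theta}$. Let $W_i=V_i/V_{i-1}$ be the pieces of its canonical flag, and let $c_i$ be their slopes. The numbers $\ell_i=\log(H_1(W_i)/H_2(W_i))$ are nonnegative, with sum $\log h(y)$. Every subquotient of $W_i$ satisfies $0\leq\log(H_1/H_2)\leq\ell_i$, whence
\[
\sigma_2^-(W_i)\geq c_i-\theta\ell_i,\qquad\sigma_1^+(W_i)\leq c_i+(1-\theta)\ell_i.
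\]
Put $I_i=[c_i-\theta\ell_i,c_i+(1-\theta)\ell_i]$. For $1\leq i<s$, we obtain
\[
\min_{i'>i}\inf I_{i'}-\max_{i'\leq i}\sup I_{i'}\leq\sigma_2^-(F^n/V_i)-\sigma_1^+(V_i)\leq\log(D_F\kappa).
\]
Thus the $I_i$ cover $[c_1,c_s]$ apart from a set of measure at most $(n-1)\log(D_F\kappa)$.

Let $p(t)=\#\{a\colon b_a<t\}$ and $\Phi(t)=\min\{kp(t),j(n-p(t))\}$. Then $0\leq\Phi\leq jk$, and
\[
j\log H(F^n)-n\log H(V)\leq\sum_{a\leq j<a'}(b_{a'}-b_a)=\int_{c_1}^{c_s}\Phi(t)\,dt.
\]
If $\dim V_{i-1}<j$, then $\Phi\leq jk-k$ to the left of $c_i$. Otherwise $\dim V_i>j$, and $\Phi\leq jk-j$ to the right of $c_i$. In either case, $\int_{I_i}\Phi\leq jk(1-\frac1n)\ell_i$. The integral above is therefore at most $jk((1-\frac1n)\log h(y)+(n-1)\log(D_F\kappa))$. Since $H(F^n)=H_1(F^n)h(y)^{-k/n}$, the lemma follows.
\end{proof}

Let $M\geq1$, and recall that $Q_0=Q/D_F^n$, which we may assume is at least $1$. Let $G_M$ be the set of $g\in G(\A)$ with $|\det g|\asymp|\det g_0|/M$, where the constants are large in terms of the support of $f_\infty$. On this set,
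\begin{equation}\label{eq:covol}
H_1(F^n)=|\det(\delta g^{-1})|\asymp MD_F^{-n(n+1)/2}.
\end{equation}
Put $\cB(M)=X^nQ^{n+1}\sum_{k=0}^n(M/(X^kQ^{k+1}))^{k/n}$.

\begin{lemma}\label{lem:count}
Let $g\in G_M$, $z\in\A^n$, and $L\geq1$. For $\xi\in F^n$, write $y_\xi=\delta g^{-1}(z+\xi)$. The set $\Xi$ of all $\xi$ such that $h(m^{-1}y_\xi)\leq Q_0L$ and $\kappa(g,y_\xi)\leq L$ satisfies $|\Xi|\ll L^{n^2+n+1}\cB(M)/M$.
\end{lemma}

\begin{proof}
Since $\cB(M)\geq M$, we may assume that $|\Xi|\geq2$. Give $F_v^{n+1}$ the norm
\[
(\xi,c)\mapsto\|(m_v^{-1}\delta_vg_v^{-1}(\xi+cz_v),c)\|,
\]
and let $\tilde H$ be the associated height. The lines through the points $(\xi,1)$ with $\xi\in\Xi$ are distinct and have height at most $Q_0L$. They span a space $\tilde V$ of dimension $j+1\geq2$. Put $k=n-j$.

The vectors in $\tilde V$ of norm at most $1$ at all finite places form a $\mathbb Z$-lattice $\Lambda$ of covolume $\asymp D_F^{(j+1)/2}\tilde H(\tilde V)$. Each of our lines meets $\Lambda$ in a lattice of rank $d$. By the product formula, every nonzero vector in the dual of that lattice has length $\gg(D_FQ_0L)^{-1/d}$. By Mahler's transference theorem, the line contains $d$ vectors of $\Lambda$ of length $\ll(D_FQ_0L)^{1/d}$ that are independent over $\R$. So a ball with radius of this order contains a spanning set of lattice points, and the number of lattice points in it is $\ll$ its volume divided by the covolume. Hence
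\begin{equation}\label{eq:points}
|\Xi|\ll D_F^{(j+1)/2}(Q_0L)^{j+1}/\tilde H(\tilde V).
\end{equation}

Fix $\xi\in\Xi$, and put $y=y_\xi$ and $V=\tilde V\cap F^n$. Then $\tilde H(\tilde V)=X^{-j}H_1(V)h_V(m^{-1}y)$, and
\[
h_V(m^{-1}y)\geq\max\{1,h_V(y)/X\}\geq(h_V(y)/X)^{k/n}.
\]
By \eqref{eq:twoways} and Lemma \ref{lem:height},
\[
\tilde H(\tilde V)\geq X^{-j-\frac kn}H_1(V)^{\frac jn}\big(H_2(V)h(y)\big)^{\frac kn}\geq X^{-j-\frac kn}H_1(F^n)^{\frac jn}h(y)^{-\frac{(j-1)k}n}(D_FL)^{-jk}.
\]
We insert this in \eqref{eq:points}, along with \eqref{eq:covol} and the bound $h(y)\leq XQ_0L$. Put $e_k=j+1+(j-1)k/n=n+1-k(k+1)/n$. The result is
\[
|\Xi|\ll L^{e_k+jk}D_F^{\frac{j+1}2+\frac{j(n+1)}2+jk}M^{-j/n}X^{n-k^2/n}Q_0^{e_k}.
\]
The exponent of $D_F$ is at most $j(n+1)+jk=ne_k$. So, apart from the power of $L$, the right side is at most the term of index $k$ in $\cB(M)/M$.
\end{proof}

\subsection{Decay in the cusp}
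It suffices to prove Theorem \ref{thm:hybrid} for finite $\cS$. Given $\alpha\colon\cS\to\mathbb C$, put $\Psi=\sum_{\pi\in\cS}\alpha(\pi)\Psi_\pi$.

\begin{lemma}\label{lem:cusp}
For each integer $A\geq1$ and each $y\in\A^n$,
\[
\int_{G(F)\backslash G_M}\kappa(g,y)^{2A}|\hat\Psi(g,y)|^2dg\ll\sum_\cD\int_{G(F)\backslash G_M}|\hat{\cD\Psi}(g,y)|^2dg,
\]
where $\cD$ runs over the words of length at most $dA$.
\end{lemma}

\begin{proof}
Fix $g$ and $0\neq V\neq F^n$. Let $P_V$ be the stabilizer of $V$. Its unipotent radical $U_V$ consists of the $1+Z$ with $Z\in\operatorname{Hom}(F^n/V,V)$. Expand $Z\mapsto\hat\Psi((1+Z)g,y)$ in the characters $\psi(\operatorname{tr}SZ)$, where $S\in\operatorname{Hom}_F(V,F^n/V)$. By cuspidality, $S=0$ does not occur.

Suppose that $Z$ is supported at one place $v$ and has operator norm at most $1$ from $\|\cdot\|_2$ to $\|\cdot\|_1$. Then $Y=g_v^{-1}Zg_v$ satisfies $Y^2=0$, $\|Y\|\leq1$, and $\|Yy_v\|\leq1$. For $g'\in U_V(\A)g$, a change of variables gives
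\begin{equation}\label{eq:move}
\hat\Psi((1+tZ)g',y)=\int((1+tY)\cdot\Psi)(g',x)\,\psi(\delta^{-1}xy)\,\psi(t\delta^{-1}xYy)\,dx.
\end{equation}
If $v$ is finite and $t=1$, then this equals $\hat\Psi(g',y)$ by Proposition \ref{prop:test}(i). Let $\|S\|_v$ be the operator norm from $\|\cdot\|_1$ to $\|\cdot\|_2$. It follows that every $S$ in the expansion satisfies $\prod_{v\nmid\infty}\|S\|_v\leq D_F$. On the other hand, comparing $H_1(V/\ker S)$ with $H_2(\operatorname{im}S)$ shows that $\prod_v\|S\|_v^{d(v)}\geq D_F\kappa_V$. Hence $\|S\|_v\geq\kappa_V^{1/d}$ for some $v\mid\infty$.

At each $v\mid\infty$, choose orthonormal bases of $(V_v,\|\cdot\|_1)$ and $(F_v^n/V_v,\|\cdot\|_2)$. Let $Z$ run over the resulting matrix units, and also over their multiples by $i$ if $v$ is complex. Each character in the expansion has frequency $\gg\kappa_V^{1/d}$ in one of these directions. By \eqref{eq:move}, the derivative of order $dA$ in such a direction is a linear combination of the $\hat{\cD\Psi}(g',y)$ with bounded coefficients. Parseval's identity now gives
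\begin{equation}\label{eq:poincare}
\kappa_V(g,y)^{2A}\int_{U_V(F)\backslash U_V(\A)}|\hat\Psi(ug,y)|^2du\ll\sum_\cD\int_{U_V(F)\backslash U_V(\A)}|\hat{\cD\Psi}(ug,y)|^2du.
\end{equation}

Since $U_V$ acts trivially on $V$ and on $F^n/V$, the function $\kappa_V$ is left invariant under $P_V(F)U_V(\A)$. Integrate \eqref{eq:poincare} over the part of $P_V(F)\backslash G_M$ where $\kappa_V>1$, and fold the result to $G(F)\backslash G_M$. With $V'$ running over the subspaces of the same dimension as $V$, we obtain
\[
\int_{G(F)\backslash G_M}\sum_{V'\colon\kappa_{V'}>1}\kappa_{V'}^{2A}|\hat\Psi|^2dg\ll\sum_\cD\int_{G(F)\backslash G_M}\#\{V'\colon\kappa_{V'}>1\}\,|\hat{\cD\Psi}|^2dg.
\]
The cardinality on the right is at most one. Summing over the dimensions finishes the proof.
\end{proof}

\subsection{The large sieve inequality}

\begin{proof}[Proof of Theorem \ref{thm:hybrid}]
Let $W=\sum_\pi\alpha(\pi)W_\pi$. By Proposition \ref{prop:test}(ii) and the usual unfolding of the Whittaker expansion along $P$,
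\begin{align}\label{eq:unfold}
\sum_{M\leq\N\nu<2M}\Big|\sum_{\pi\in\cS}\alpha(\pi)s_\nu(\pi)\Big|^2&\ll\int_{U(\A)\backslash G_M}|W(g,e_ng)|^2dg\notag\\
&=\int_{P(F)\backslash G_M}|\Psi(g,e_ng)|^2dg=\int_{G(F)\backslash G_M}\sum_{w\in F^n}|\Psi(g,wg)|^2dg.
\end{align}
For $z\in\A^n$, Poisson summation gives
\[
\sum_{w\in F^n}\Psi(g,wg)\psi(wz)=|\det g|^{-1}\sum_{\xi\in F^n}\hat\Psi(g,y_\xi).
\]
Put $\omega(g,y)=(\kappa(g,y)+h(m^{-1}y)/Q_0)^{2A}$ with $A=n^2+1$. Lemma \ref{lem:count} and a dyadic decomposition show that $\sum_\xi\omega(g,y_\xi)^{-1}\ll\cB(M)/M$, uniformly in $z$ and $g\in G_M$. We apply the Cauchy--Schwarz inequality with the weight $\omega$ and integrate over $z\in F^n\backslash\A^n$. This yields
\[
\sum_{w\in F^n}|\Psi(g,wg)|^2\ll\frac{\cB(M)}{M|\det g|}\int_{\A^n}\omega(g,y)|\hat\Psi(g,y)|^2dy.
\]
Since $M|\det g|\asymp|\det g_0|$, Lemma \ref{lem:cusp} shows that \eqref{eq:unfold} is
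\[
\ll\frac{\cB(M)}{|\det g_0|}\int_{\A^n}\int_{G(F)\backslash G_M}\Big(\Big(\frac{h(m^{-1}y)}{Q_0}\Big)^{2A}|\hat\Psi(g,y)|^2+\sum_\cD|\hat{\cD\Psi}(g,y)|^2\Big)dg\,dy.
\]

For any $\varphi_\pi\in\pi$, we have $\int_{G(F)\backslash G_M}|\sum_{\pi\in\cS}\varphi_\pi|^2\ll\sum_{\pi\in\cS}\|\varphi_\pi\|^2$. To see this, majorize the indicator function of $G_M$ by a nonnegative function of $\log|\det g|$ whose Fourier transform is supported in $(-1,1)$. The cross terms then vanish because $\cS$ is well-spaced. Parts (iii) and (iv) of Proposition \ref{prop:test} therefore give
\[
\sum_{M\leq\N\nu<2M}\Big|\sum_{\pi\in\cS}\alpha(\pi)s_\nu(\pi)\Big|^2\ll_{n,d}\cB(M)\sum_{\pi\in\cS}R_\pi|\alpha(\pi)|^2.
\]
We have $R_\pi\ll(QX)^\epsilon$ by \eqref{eq:Li}, and the sum of $\cB(M)$ over powers of two $M\leq N$ is $\ll\cB(N)\log(2QX)$. The theorem follows by duality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
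Take $m=1$ and $\cS=\kF_n(Q)$, and let $a$ be supported on the $\nu$ for which every $\nu_\kp$ has at most one part.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

From now on, $F$ is fixed. Let $\pi$ on $\GL_n$ and $\tau$ on $\GL_k$ have coprime conductors of sizes $Q$ and $r$. At length $Q^kr^n$, the dual sum in \eqref{eq:FE} has essentially one term. If the conductor and central character of $\tau$ are fixed, then the root number splits into a function of $\pi$ times a function of $\tau$. A suitable linear combination of the $r^{k-1}$ available $\tau$ therefore correlates with every $\pi$ at once. (Young \cite{Young} used the Rankin--Selberg functional equation to obtain upper bounds for a large sieve on $\GL_3$.) The correlation involves all of the $s_\nu$, and most of the work lies in passing to Hecke eigenvalues without GRC.

\subsection{Preliminary lemmas}

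\begin{lemma}\label{lem:many}
Fix $n\geq1$, $\eta>0$, a prime $\kp_0$, and a unitary supercuspidal representation $\rho$ of $G(F_{\kp_0})$. For each prime $\kq$ of sufficiently large norm, there are $\gg\N\kq^n$ representations $\pi\in\kF_n$ such that
\begin{enumerate}[\upshape(i)]
\item $\pi_\infty$ is spherical and $|\mu_{j,\pi}(v)|\leq\eta$ for all $j$ and $v$,
\item $\pi_{\kp_0}$ is an unramified twist of $\rho$,
\item $\pi_\kq$ has conductor $\kq$ and ramified central character, and $\pi$ is unramified at all other primes.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each $K_\kp$ volume one. Define $f=f_\infty\prod_\kp f_\kp$ on $\R_{>0}\backslash G(\A)$ as follows. The factor $f_\infty$ is smooth, compactly supported, and spherical. The factor $f_{\kp_0}$ is a diagonal matrix coefficient of $\tilde\rho$, restricted to $|\det|=1$. At $\kq$, take $f_\kq=\mathbf e_1-\mathbf e_0$, where $\mathbf e_1$ and $\mathbf e_0$ are the idempotents of $K_1(\kq)$ and $\cO_\kq^\times K_1(\kq)$. All other factors are the indicator functions of $K_\kp$. If $\pi(f)\neq0$, then (ii) and (iii) hold, and $\pi(f)$ has bounded rank and bounded operator norm.

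The integrals of $f_{\kp_0}$ over translates of unipotent radicals vanish. So the kernel $\sum_{\gamma\in G(F)}f(x^{-1}\gamma x')$ is cuspidal in $x'$. Let $\Omega=\Omega_\infty K$, where $\Omega_\infty$ is a fixed compact neighborhood of $1$. Put $m_\pi=\int_\Omega\sum_\varphi|\pi(f)\varphi(x)|^2dx$, where $\varphi$ runs over an orthonormal basis of $\pi$. Then $m_\pi\ll_{f_\infty}1$, and Parseval's identity gives
\[
\sum_{\pi\in\kF_n}m_\pi=\sum_{\gamma\in G(F)}\int_\Omega(f*f^*)(x^{-1}\gamma x)\,dx.
\]
Only the $\gamma$ in a finite set independent of $\kq$ contribute. If $\gamma\neq1$ is one of them and $\N\kq$ is large, then $\gamma$ fixes a proportion at most $\N\kq^{-1}$ of the nonzero vectors modulo $\kq$. Since $\mathbf e_1(1)=\N\kq^n-1$ and $\mathbf e_0(1)\ll\N\kq^{n-1}$, we conclude that
\begin{equation}\label{eq:mass}
\sum_{\pi\in\kF_n}m_\pi=c\|f_\infty\|_2^2\N\kq^n+O_{f_\infty}(\N\kq^{n-1}),
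\end{equation}
where $c>0$ is independent of $f_\infty$ and $\kq$.

Let $p$ run over the power sums $\sum_j\mu_j(v)^i$ with $1\leq i\leq n$ and $v\mid\infty$. There is an $\eta'>0$ such that $\sum_p|p(\mu)|^2\leq\eta'$ implies the bounds in (i). Fix a Weyl-invariant Paley--Wiener function $\Phi$ with $\Phi(0)=1$. Let $f_\infty$ and $f_{\infty,p}$ have spherical transforms $\Phi(R\mu)$ and $p(\mu)\Phi(R\mu)$. By the spherical Plancherel formula, $\|f_{\infty,p}\|_2/\|f_\infty\|_2\to0$ as $R\to\infty$. Fix $R$ so that $\sum_p\|f_{\infty,p}\|_2^2\leq\frac14\eta'\|f_\infty\|_2^2$. Replacing $f_\infty$ by $f_{\infty,p}$ multiplies $m_\pi$ by $|p(\mu_\pi)|^2$. So by \eqref{eq:mass} and Chebyshev's inequality, the $\pi$ that satisfy (i) carry at least half of $\sum_\pi m_\pi$ once $\N\kq$ is large.
\end{proof}

Fix $2\leq k\leq n$, $0<\eta\leq\frac1{20}$, and distinct primes $\kp_0,\kp_1$. Since $\log\cB_k(Y,r)$ is convex in $\log Y$, it follows from \eqref{eq:ranges} that
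\begin{equation}\label{eq:convex}
\cB_k(Y,r)\ll r^{k+1}Y^{\frac12-\frac1{2k}}\quad(1\leq Y\leq r^{2k}),\qquad\cB_k(Y,r)\ll Y+r^kY^{\frac12}\quad(Y\geq r^2).
\end{equation}
We call $\nu$ squarefull if $\kn(\nu)$ is squarefull.

\begin{lemma}\label{lem:aux}
For large $r$, there are a prime $\kr$ with $r<\N\kr\leq2r$ and a set $\cT\subseteq\kF_k$ with $|\cT|\asymp r^{k-1}$ that have the following properties. All $\tau\in\cT$ satisfy the conditions of Lemma \ref{lem:many} with $(\kp_1,\kr)$ in place of $(\kp_0,\kq)$. They have a common central character and a common component at $\kp_1$. Finally,
\begin{equation}\label{eq:typical}
\sum_{\substack{\N\nu\leq Y\\\nu\textup{ squarefull}}}|s_\nu(\tau)|^2\ll r^\epsilon Y^{1-\frac1{2k}}\qquad(\tau\in\cT,\ 1\leq Y\leq r^{2k}).
\end{equation}
\end{lemma}

\begin{proof}
As $\kr$ varies, Lemma \ref{lem:many} provides $\gg r^{k+1}/\log r$ candidates $\tau$, all with $C(\tau)\ll r$. There are $O(Y^{1/2+\epsilon})$ squarefull $\nu$ with $\N\nu\leq Y$. For each of them, Theorem \ref{thm:hybrid} gives $\sum_\tau|s_\nu(\tau)|^2\ll r^\epsilon\cB_k(Y,r)$. So by \eqref{eq:convex}, the bound \eqref{eq:typical} holds on average over the candidates. By Markov's inequality, it holds for half of them simultaneously for all dyadic $Y$. For each $\kr$, there are $O(r)$ possible central characters, since their conductors divide $\kp_1^{O(1)}\kr$ and their archimedean parameters are bounded. The central character determines $\tau_{\kp_1}$ up to $k$ possibilities. The lemma follows from the pigeonhole principle.
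\end{proof}

\subsection{Removing large squarefull parts}
Let $\nu^\sharp$ be the part of $\nu$ at the primes where $|\nu_\kp|\geq2$. The next proof uses the power sieve, which originates in \cite{HB} and which Jiang \cite{Jiang} applied to a single Rankin--Selberg $L$-function. We apply it to positive semidefinite matrices of Rankin--Selberg coefficients, of the kind considered in \cite{PT}.

\begin{proposition}\label{prop:sparse}
For each $\eta_0>0$, there is an $\eta_1>0$ with the following property. If $\cT$ is as in Lemma \ref{lem:aux}, $r\geq M^{\eta_0}$, and $r^{2k}\leq M^{1-\eta_0}$, then for all $\beta\colon\cT\to\mathbb C$,
\[
\sum_{\substack{M<\N\nu\leq2M\\\N\nu^\sharp>M^{\eta_0}}}\Big|\sum_{\tau\in\cT}\beta(\tau)s_\nu(\tau)\Big|^2\ll_{\eta_0}M^{1-\eta_1}\|\beta\|_2^2.
\]
\end{proposition}

\begin{proof}
All matrices in this proof are indexed by $\cT$. We write $A\lesssim B$ if, for each $\epsilon>0$, there is a $c_\epsilon>0$ such that $c_\epsilon M^\epsilon B-A$ is positive semidefinite. By Schur's product theorem, the entrywise product $\circ$ with a positive semidefinite matrix preserves this relation. Put
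\[
K_\nu=\big(s_\nu(\tau)\overline{s_\nu(\tau')}\big)_{\tau,\tau'},\qquad\Lambda(\kn)=\big(\lambda_{\tau\times\tilde\tau'}(\kn)\big)_{\tau,\tau'},\qquad\Gamma(Z)=\sum_{\N\kn\leq Z}\Lambda(\kn).
\]

{\it Step 1: Local factors.} The parameter of $\tau_\kr$ is the sum of $k-1$ unramified characters and one unitary character $\xi_\tau$ of conductor $\kr$. The restriction of $\xi_\tau$ to the units does not depend on $\tau$. Hence $L(s,\tau\times\tilde\tau')$ has a conductor $\cC\asymp r^{2k-2}$ that is independent of $\tau$ and $\tau'$. Moreover, with $c_\tau=\xi_\tau(\varpi_\kr)$ and a fixed integer $e\geq1$,
\[
L(s,\tau\times\tilde\tau')=(1-\N\kp_1^{-es})^{-1}(1-c_\tau\overline{c_{\tau'}}\N\kr^{-s})^{-1}\sum_\nu K_\nu(\tau,\tau')\N\nu^{-s}.
\]
So $\Lambda(\kn)$ dominates $\sum_{\kn(\nu)=\kn}K_\nu$. Conversely, $\Gamma(Z)$ is dominated by a sum of $O(\log^22Z)$ conjugates of $\sum_{\N\nu\leq Z}K_\nu$ by diagonal unitary matrices.

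The operator norm of $\sum_{\N\nu\leq Z}K_\nu$ is $\ll(MZ)^\epsilon(Z+r^kZ^{1/2})$. For $Z\geq r^2$, this follows from Theorem \ref{thm:hybrid} and \eqref{eq:convex}. For $Z\leq r^2$, it follows from bounding the trace by \eqref{eq:Li}. Next, $s_\nu s_{\nu'}$ is a linear combination of the $s_{\nu''}$ with $\kn(\nu'')=\kn(\nu)\kn(\nu')$. The coefficients are nonnegative, and evaluation at $(1,\ldots,1)$ shows that they are $\ll(\N\nu'')^\epsilon$. By \eqref{eq:Li} and the Cauchy--Schwarz inequality, we conclude that
\begin{equation}\label{eq:Gamma}
\|\Gamma(Z)\circ I\|\ll(MZ)^\epsilon Z,\qquad\|\Gamma(Z)\circ\Gamma(Z')\|\ll(MZZ')^\epsilon\big(ZZ'+r^k\sqrt{ZZ'}\big).
\end{equation}

{\it Step 2: The functional equation.} Let $\chi$ be an even primitive Dirichlet character, possibly trivial, whose conductor $b$ is squarefree and coprime to $D_F\N(\kp_1\kr)$. For $1\ll Y\ll M$, put
\[
S_\chi(Y)=\sum_\kn\Lambda(\kn)\chi(\N\kn)\phi(\N\kn/Y).
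\]
We apply \eqref{eq:FE} to $\tau\otimes(\chi\circ\N)$ and $\tilde\tau'$. The conductor is $b^{dk^2}\cC$, and there is a pole only if $\chi=1$ and $\tau=\tau'$. The local root numbers away from $\kr$ are independent of $(\tau,\tau')$, by \eqref{eq:eps} and because the central character and the component at $\kp_1$ are fixed. At $\kr$, \eqref{eq:eps} shows that the root number is a function of $\tau$ times a function of $\tau'$. We may take both factors to have modulus one.

Expand $\phi^*$ in its Taylor series in the archimedean parameters. Since $\eta\leq\frac1{20}$, Cauchy's estimate and \eqref{eq:dual} show that each monomial of degree $i$ contributes $O(2^{-i}w(y))$ times a bounded function of $\tau$ and a bounded function of $\tau'$, where $w(y)=y^{-1/4}(1+y)^{-2}$. For positive semidefinite $A$, we have $2|\langle Ax,x'\rangle|\leq\langle Ax,x\rangle+\langle Ax',x'\rangle$. Applying this to $A=\overline{\Lambda(\kn)}$ in each term, we obtain
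\begin{equation}\label{eq:matrixFE}
|\langle S_\chi(Y)\beta,\beta\rangle|\ll\mathbf 1_{\chi=1}M^\epsilon Y\|\beta\|_2^2+b^{O(1)}\langle E(Y)\beta,\beta\rangle.
\end{equation}
Here $E(Y)$ denotes a matrix of the form
\[
E(Y)=\frac Y{\sqrt\cC}\,\Theta\circ\sum_{Z=1,2,4,\ldots}w\Big(\frac{YZ}\cC\Big)\overline{\Gamma(Z)},
\]
where $\Theta$ is positive semidefinite with diagonal entries at most $1$. An average of such matrices has the same form. We have $\sum_Zw(YZ/\cC)Z^a\ll(\cC/Y)^a$ for fixed $\frac14<a<\frac94$. So if $YY'=M$, then \eqref{eq:Gamma} gives
\begin{equation}\label{eq:E}
E(Y)\circ I\lesssim r^{k-1}I,\qquad E(Y)\circ E(Y')\lesssim(\cC+r^k\sqrt M)I\lesssim M^{1-\eta_0/2}I.
\end{equation}

{\it Step 3: Decomposition.} Let $J$ be a large integer, to be chosen in terms of $\eta_0$. For $2\leq j<J$, say that $\nu$ has type $j$ if every nonzero $|\nu_\kp|$ equals $j$. Say that it has type $J$ if every nonzero $|\nu_\kp|$ is at least $J$. If $\N\nu^\sharp>M^{\eta_0}$, then the part of $\nu$ of some type has norm greater than $M^{\eta_0/J}$. Let $\cP$ be the sum of the $K_\nu$ over the $\nu$ of type $j$ with $Y<\N\nu\leq2Y$, and put $Y'=M/Y$. By multiplicativity and a dyadic decomposition, it suffices to bound $\|\cP\circ S_1(Y')\|$ by $M$ with a power saving whenever $M^{\eta_0/J}\ll Y\ll M$. By \eqref{eq:matrixFE},
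\[
S_1(Y')\lesssim Y'I+E(Y'),\qquad\cP\lesssim S_1(Y)\lesssim YI+E(Y).
\]

Suppose first that $Y\leq r^k$. By \eqref{eq:typical} and \eqref{eq:E},
\[
\cP\circ S_1(Y')\lesssim Y'\cP\circ I+(YI+E(Y))\circ E(Y')\lesssim\big(MY^{-\frac1{2k}}+r^{2k-1}+M^{1-\frac{\eta_0}2}\big)I,
\]
which suffices.

Now suppose that $Y>r^k$. Let $L$ be a small power of $M$. Let $\mathcal L$ be the set of primes $\ell\in(L,2L]$ with $\ell\equiv1\pmod{2j}$ and $\ell\nmid D_F\N(\kp_1\kr)$, so that $|\mathcal L|\gg_JL/\log L$. For each $\ell\in\mathcal L$, choose a character $\chi_\ell$ modulo $\ell$ of order $j$. It is even. Every norm that occurs in $\cP$ is a $j$-th power times one of $O_J(M^{1/J})$ integers $a\ll M$. Indeed, we take $a=1$ if $j<J$, and we let $a$ run over the $J$-full integers if $j=J$. For such a norm and the corresponding $a$,
\[
\sum_{\ell\in\mathcal L}\overline{\chi_\ell(a)}\chi_\ell(\N\nu)=|\mathcal L|-O(\log M).
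\]
Therefore
\[
\cP\lesssim L^{-2}\sum_a\sum_\kn\Lambda(\kn)\phi\Big(\frac{\N\kn}Y\Big)\Big|\sum_{\ell\in\mathcal L}\overline{\chi_\ell(a)}\chi_\ell(\N\kn)\Big|^2\lesssim M^{1/J}\Big(\frac YLI+L^cE(Y)\Big),
\]
where $c$ depends only on $k$ and $d$. In the last step, we expanded the square, bounded the terms $\ell=\ell'$ by $S_1(Y)$, and applied \eqref{eq:matrixFE} with $\chi=\chi_\ell\overline{\chi_{\ell'}}$ to the others. We have $Y'r^{k-1}\leq M/r\leq M^{1-\eta_0}$. So \eqref{eq:Gamma} and \eqref{eq:E} give
\[
\cP\circ S_1(Y')\lesssim M^{1/J}\Big(\frac YLI\circ S_1(Y')+L^cE(Y)\circ(Y'I+E(Y'))\Big)\lesssim M^{1+1/J}\big(L^{-1}+L^cM^{-\frac{\eta_0}2}\big)I.
\]
We finish by taking $L=M^{\eta_0/(2c+2)}$ and then $J$ so large that $M^{1/J}\leq L^{1/2}$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We first dispose of the two outer ranges in \eqref{eq:ranges}. Lemma \ref{lem:many} gives $\Delta_n(N,Q)\geq|\kF_n(Q)|\gg Q^{n+1}/\log Q$, which suffices for $N\leq Q^2$. For $N\geq Q^{2n}$, fix $\pi_0\in\kF_n$ attached to an irreducible Artin representation. For example, take the automorphic induction \cite[Chapter 3]{AC} of a finite order Hecke character of a cyclic extension of degree $n$ whose Galois conjugates are distinct. By Chebotarev's theorem, $\lambda_{\pi_0}(\kp)=n$ for a positive proportion of $\kp$. So if $Q\geq C(\pi_0)$, then $\Delta_n(N,Q)\geq\sum_{\N\kn\leq N}|\lambda_{\pi_0}(\kn)|^2\gg N/\log N$.

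Both $\Delta_n(N,Q)$ and $N/\cB_n(N,Q)$ are nondecreasing in $N$. It is therefore enough to treat the ranges
\begin{equation}\label{eq:range}
Q^{2k-2+\eta_2}\leq N\leq Q^{2k-\eta_2},\qquad2\leq k\leq n,
\end{equation}
for each fixed $\eta_2>0$ and large $Q$.

Let $\phi_0^*$ be the function $\phi^*$ for $\GL_n\times\GL_k$ with all parameters equal to zero. It does not vanish identically. Choose $B$ so that $\sum_{\N\kn=b}|\lambda_{\pi\times\tau}(\kn)|\leq b^B$ for all $b\geq1$, $\pi\in\kF_n$, and $\tau\in\kF_k$. By \eqref{eq:dual}, the function $y^{B+4}|\phi_0^*(y)|$ attains its maximum at some $y_0>0$. Then
\begin{equation}\label{eq:first}
\sum_{b\geq2}b^B|\phi_0^*(by_0)|\leq(\zeta(4)-1)|\phi_0^*(y_0)|\leq\tfrac1{10}|\phi_0^*(y_0)|.
\end{equation}

Let $\eta$, $c_1$, and $c_2$ be small positive constants. Take $\cT$ from Lemma \ref{lem:aux} with $r=c_2(N/Q^k)^{1/n}$. Let $\cF\subseteq\kF_n(Q)$ consist of the representations from Lemma \ref{lem:many} for the primes $\kq\neq\kr$ with $c_1Q<\N\kq\leq(1+\eta)c_1Q$. By \eqref{eq:ranges},
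\begin{equation}\label{eq:sizes}
|\cF||\cT|\gg Q^{n+1}r^{k-1}/\log Q\gg\cB_n(N,Q)/\log Q.
\end{equation}

Let $\pi\in\cF$ and $\tau\in\cT$. Their conductors are coprime, so $L(s,\pi\times\tau)=\sum_\nu s_\nu(\pi)s_\nu(\tau)\N\nu^{-s}$. This function is entire and has conductor $\cC_\pi=D_F^{nk}\N\kq_\pi^k\N\kq_\tau^n$. By \eqref{eq:eps}, the local root number at $\kp\nmid\kq_\tau$ depends only on $\pi$, because the central character of $\tau$ is fixed. At $\kp\mid\kq_\tau$, it is $\epsilon(\frac12,\tau_\kp)^n$ times a fixed power of the central character of $\pi$ at $\varpi_\kp$. At infinity, it is $1$. Hence $\epsilon(\pi\times\tau)=u(\pi)u'(\tau)$ with $|u|=|u'|=1$.

Choose $M$ so that $M/\cC_\pi=y_0(1+O(\eta))$ for all $\pi\in\cF$. If $c_2$ is small enough, then $M\asymp N$ and $4M\leq N$. If $\eta$ is small enough, then \eqref{eq:FE}, \eqref{eq:dual}, and \eqref{eq:first} give
\[
\sum_\nu s_\nu(\pi)s_\nu(\tau)\phi\Big(\frac{\N\nu}M\Big)=u(\pi)u'(\tau)\sqrt{y_0M}\,\phi_0^*(y_0)(1+z_{\pi,\tau}),\qquad|z_{\pi,\tau}|\leq\tfrac12.
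\]
Put $A(\nu)=\sum_{\pi\in\cF}\overline{u(\pi)}s_\nu(\pi)$ and $A'(\nu)=\sum_{\tau\in\cT}\overline{u'(\tau)}s_\nu(\tau)$. Summing over $\pi$ and $\tau$, we find that
\begin{equation}\label{eq:correlation}
\sum_{M/4<\N\nu\leq4M}|A(\nu)A'(\nu)|\gg\sqrt M|\cF||\cT|.
\end{equation}

By \eqref{eq:range}, we have $r\gg Q^{\eta_2/n}$ and $r^{2k}\leq r^{2n}\ll MQ^{-\eta_2}$. Theorem \ref{thm:hybrid} and \eqref{eq:sizes} then give
\begin{equation}\label{eq:norms}
\sum_{\N\nu\leq4M}|A(\nu)|^2\ll Q^\epsilon|\cF|^2|\cT|,\qquad\sum_{\N\nu\leq4M}|A'(\nu)|^2\ll Q^\epsilon M|\cT|.
\end{equation}
Moreover, Proposition \ref{prop:sparse} applies to each dyadic piece of \eqref{eq:correlation} for every sufficiently small $\eta_0$. Together with the first bound in \eqref{eq:norms}, it shows that the terms with $\N\nu^\sharp>N^{\eta_0}$ contribute $\ll Q^\epsilon M^{(1-\eta_1)/2}|\cF||\cT|$ to \eqref{eq:correlation}. This is negligible. The Cauchy--Schwarz inequality and the second bound in \eqref{eq:norms} now yield
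\[
\sum_{\substack{\N\nu\leq N\\\N\nu^\sharp\leq N^{\eta_0}}}|A(\nu)|^2\gg Q^{-\epsilon}|\cF|^2|\cT|.
\]
Each $\nu$ is determined by $\nu^\sharp$ and a squarefree ideal $\kn$, and $s_\nu(\pi)=s_{\nu^\sharp}(\pi)\lambda_\pi(\kn)$. By duality and \eqref{eq:Li}, the left side is at most
\[
\Delta_n(N,Q)\sum_{\pi\in\cF}\sum_{\N\nu^\sharp\leq N^{\eta_0}}|s_{\nu^\sharp}(\pi)|^2\ll Q^\epsilon N^{\eta_0}\Delta_n(N,Q)|\cF|.
\]
Thus $\Delta_n(N,Q)\gg Q^{-\epsilon}N^{-\eta_0}|\cF||\cT|$. Since $\eta_0$ is arbitrarily small, the theorem follows from \eqref{eq:sizes}.
\end{proof}

\end{document}
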